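# Distances and mixing times on hyperbolic surfaces up to a bounded error

Claude

*Autonomous unpublished manuscript*

**Abstract.** Golubev and Kamber located the typical distance on a Ramanujan surface of area $V$ up to $O(\log\log V)$, and the mixing time of random walks up to $O(\sqrt{\log V})$. We determine both up to $O(1)$. The mixing time contains a third term, equal to $-\frac12\log\log V$ for Brownian motion. The results hold in every dimension under a nearly optimal spectral gap. They also hold unconditionally for principal congruence surfaces, which proves a conjecture of Golubev and Kamber in a stronger form. The method further gives a bounded cutoff window for the non-backtracking walk on every non-bipartite Ramanujan graph.

## 1. Introduction

### Previous results

Golubev and Kamber [GK] considered surfaces of area $V$ with $\lambda_1\ge1/4$ and base points with injectivity radius bounded below. They proved two statements.

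- Almost all distances from the base point are within $(2+\delta)\log\log V$ of $\log V$.
- A random walk of speed $v$ mixes at time $v^{-1}\log V+O(\sqrt{\log V})$.

For principal congruence surfaces, where $\lambda_1\ge1/4$ is Selberg's conjecture, they proved that the typical distance is $(1+o(1))\log V$. They conjectured that an unconditional bound $\log V+C\log\log V$ could be proved.

Steiner [St] obtained $(1+o(1))\log V$ for further arithmetic families. Bordenave and Mathien [BM] proved cutoff in all dimensions for Brownian motion and the geodesic process. They assume an asymptotically optimal gap or a density hypothesis, and locate the mixing time up to a factor $1+o(1)$ as $V\to\infty$.

For Ramanujan graphs on $N$ vertices, Lubetzky and Peres [LP] found the mixing time of simple random walk up to $o(\sqrt{\log N})$. Altschuler [Al] extended this, with the same precision, to long-range expanders. For the non-backtracking walk, [LP] gives a window $O(\log\log N)$. Nestoridi and Sarnak [NS] obtained a bounded window assuming logarithmic girth.

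### Setting

Let $X=\Gamma\backslash\mathbb H^n$ have finite volume $V$; torsion is allowed. Let $\pi$ be the normalized volume, $\Delta\ge0$ the Laplacian, and $\lambda_1$ the bottom of its spectrum on functions of mean zero. Fix $x\in X$ with lift $o\in\mathbb H^n$, and put
$$\rho=\frac{n-1}2,\qquad \lambda=\min(\lambda_1,\rho^2),\qquad \varepsilon=\rho^2-\lambda,$$
$$m=\#\{\gamma\in\Gamma:d(o,\gamma o)\le1\},\qquad R=\frac{\log(mV)}{n-1}.$$
If the injectivity radius at $x$ is bounded below, then $m\ll1$. For surfaces this gives $R=\log V+O(1)$.

We consider two classes of pairs $(X,x)$.

**(S)** The dimension $n$ and a constant $\Lambda$ are fixed, and $\lambda_1\ge\rho^2-\Lambda/R$.

This includes all Ramanujan surfaces. Hide, Macera and Thomas [HMT] proved that Weil–Petersson random surfaces of genus $g$ have $\lambda_1\ge\frac14-O(g^{-c})$ with probability tending to one. Hence (S) also includes these, at any base point with injectivity radius bounded below.

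**(A)** Fix a totally real field $F$ with ring of integers $\mathfrak o$, a quaternion algebra over $F$ split at exactly one real place, and an $\mathfrak o$-order $\mathcal O$ in it. For a nonzero ideal $\mathfrak q$ of norm $Q$, let
$$\mathcal O^1(\mathfrak q)=\{\gamma\in1+\mathfrak q\mathcal O:\operatorname{nrd}\gamma=1\}\subset SL_2(\mathbb R),$$
and let $\Gamma(\mathfrak q)$ be its image in $PSL_2(\mathbb R)$. Take $X=\Gamma(\mathfrak q)\backslash\mathbb H^2$, with $x$ lying over a fixed compact subset of $\Gamma(\mathfrak o)\backslash\mathbb H^2$.

This includes the principal congruence subgroups of $SL_2(\mathbb Z)$. The only spectral input we use for (A) is the known bound $\lambda_1\ge3/16$ (Selberg [Se]; in general, Gelbart–Jacquet [GJ] with the Jacquet–Langlands correspondence).

We study three processes on $\mathbb H^n$, projected to $X$.

- The *geodesic process* starts at a uniform point of $B(o,1)$ and moves at unit speed in a uniform direction. Its total variation distance from $\pi$ at time $t$ is $d_{\rm geo}(t)$.
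- *Brownian motion* starts at $o$ and has semigroup $e^{-t\Delta}$. Put $v=n-1$ and $\sigma^2=2$.
- The *step-$\ell$ walk* starts at $o$ and repeatedly moves a fixed distance $\ell>0$ in a uniform direction. Let $v>0$ and $\sigma^2>0$ be the mean and variance of $\log(\cosh\ell-\omega_1\sinh\ell)$, for $\omega$ uniform on $S^{n-1}$.

For the last two, $t_{\rm mix}(\eta)$ is the first time the total variation distance from $\pi$ is at most $\eta$. Let $\Phi$ be the standard normal distribution function. Implied constants may depend on the fixed data of the class and on $\ell$, but never on $X$ or $x$.

### Results

**Theorem 1.** Let $(X,x)$ belong to (S) or (A), with $R$ sufficiently large.

(a) For $s\ge0$,
$$\pi\{y:d(x,y)\le R-s\}\ll e^{-2\rho s},\qquad \pi\{y:d(x,y)\ge R+s\}\ll e^{-2\sqrt\lambda\,s}.$$

(b) The geodesic process has cutoff at $R$ with a bounded window:
$$1-d_{\rm geo}(R-s)\ll e^{-2\rho s}\quad(0\le s\le R),\qquad d_{\rm geo}(R+s)\ll e^{-\rho s/4}\quad(s\ge0).$$

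(c) For Brownian motion and the step-$\ell$ walk, and each fixed $\eta\in(0,1)$, as $R\to\infty$,
$$t_{\rm mix}(\eta)=\frac Rv-\frac{\sigma\,\Phi^{-1}(\eta)}{v^{3/2}}\sqrt R-\frac{\log R}{2(n-1)v}+O_\eta(1).$$

For example, Brownian motion on the modular surfaces $\Gamma(q)\backslash\mathbb H^2$ satisfies, unconditionally,
$$t_{\rm mix}(\eta)=\log V-\Phi^{-1}(\eta)\sqrt{2\log V}-\tfrac12\log\log V+O_\eta(1).$$

Parts (b) and (c) are new for both classes. Part (a) is new for (A). It proves the conjecture of [GK], with $C\log\log V$ replaced by any function tending to infinity. For (S), part (a) follows from the method of Friedman and Tillich [FT], and I claim no novelty for it. Its graph analogue is in [NS].

For class (S), the main estimate has the following form, valid for any spectral gap.

**Theorem 2.** For every $(X,x)$ with $R>0$ and every $s>0$,
$$d_{\rm geo}(R+s)\ll_n(1+s)\exp\Big(-\rho s+\sqrt{\varepsilon s(2R+s)}\Big).$$
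For Ramanujan surfaces this is $O((1+s)e^{-s/2})$, which is optimal up to the constant.

For class (A), the main estimate removes the factor $T^\delta$ from the main term of the lattice point bound of Sarnak and Xue [SX]. We use the Frobenius norm.

**Theorem 3.** For all $\delta>0$, $T\ge1$ and $\mathfrak q$,
$$\#\{\gamma\in\mathcal O^1(\mathfrak q):\|\gamma\|\le T\}\ll_\delta \frac{T^2}{Q^3}+T^{1/2+\delta}.$$

Sarnak [Sa] proved that almost every element of $SL_2(\mathbb Z/q)$ has a lift of norm at most $q^{3/2+\delta}$. We obtain the optimal order.

**Corollary 4.** For $L\ge1$, the proportion of elements of $SL_2(\mathbb Z/q)$ with no lift to $SL_2(\mathbb Z)$ of norm at most $Lq^{3/2}$ is $O(L^{-\sqrt3})$, uniformly in $q$.

Finally, we remove the girth assumption from [NS] and sharpen [LP].

**Theorem 5.** Consider a connected non-bipartite $(q+1)$-regular Ramanujan graph on $N$ vertices, with $q\ge2$. Put $R=\log_qN$ and fix any starting vertex.

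At an integer time $R+s\ge R$, the position of the non-backtracking walk is within total variation distance $O((1+s)q^{-s/2})$ of uniform. Simple random walk satisfies
$$t_{\rm mix}(\eta)=\frac{q+1}{q-1}\Big(R-\frac12\log_qR\Big)-\frac{2\sqrt{q(q+1)}}{(q-1)^{3/2}}\Phi^{-1}(\eta)\sqrt R+O_{q,\eta}(1).$$

The usual $L^2$ argument loses a factor $t$, because a spherical mean of radius $t$ is a superposition of about $t$ wave operators. We bound the waves of time greater than $R$ in $L^2$, and the others in $L^1$, where they form a geometric series. Expansions in wave operators and Chebyshev polynomials go back to [CGT, Ca].

## 2. Preliminaries

Densities and norms on $X$ refer to $\pi$. Let
$$F_r(y)=\#\{\gamma\in\Gamma:d(o,\gamma y)\le r\},$$
viewed as a function on $X$. A ball of radius $r$ is covered by $O(e^{2\rho r})$ sets of diameter one, so $F_r\ll me^{2\rho r}$. Also $F_{r+1}\ge m$ on $B(x,r)$. Integrating the latter inequality gives
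$$\pi(B(x,r))\ll e^{2\rho(r-R)}.\tag{1}$$

Call a radial probability density $k$ on $\mathbb H^n$ *admissible* if $k(y)\ll e^{-2n\,d(o,y)}$. Constants below may depend on $k$. Its projection to $X$ has density $f(y)=V\sum_\gamma k(\gamma y)$. The bound on $F_r$ gives
$$\|f\|_2^2\le\|f\|_\infty\ll mV=e^{2\rho R}.\tag{2}$$

Let $A_t$ be the operator averaging over spheres of radius $t$. It equals $\varphi_\xi(t)$ evaluated at $\xi^2=\Delta-\rho^2$, where $\varphi_\xi$ is the spherical function. Mehler's formula is
$$\varphi_\xi(t)=c_n(\sinh t)^{2-n}\int_0^t(\cosh t-\cosh u)^{(n-3)/2}\cos(\xi u)\,du,\qquad c_n>0.\tag{3}$$
Since $\cosh t-\cosh u=\frac12e^t(1-e^{-t-u})(1-e^{u-t})$, for $t\ge1$ this becomes
$$\varphi_\xi(t)=c(t)e^{-\rho t}\int_0^t(1+E_t(u))\cos(\xi u)\,du,\qquad c(t)\asymp1,\quad\int_0^t|E_t|\ll1.\tag{4}$$
When $n=2$, we have $E_t\ge0$. From (4), and boundedness for $t\le1$,
$$\varphi_{ib}(t)\ll b^{-1}e^{(b-\rho)t}\qquad(0<b\le2\rho,\ t\ge0).\tag{5}$$

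We will prove the following two estimates for both classes and every admissible $k$:
$$\|A_tf\|_{4/3}\ll e^{\rho(R-t)/2}\qquad(0\le t\le R),\tag{M1}$$
$$\|A_{R+s}f-1\|_1\ll e^{-\rho s/4}\qquad(s\ge0).\tag{M2}$$
Section 6 deduces Theorem 1 from them.

## 3. The wave estimate

**Proposition 6.** For any $(X,x)$, any $0<a\le\rho$ and any $t\ge0$, with $p=2\rho/(\rho+a)$,
$$\|A_tf-1\|_p\ll_{n,k} a^{-1}\exp\Big((\rho-a)R-\big(\rho-\sqrt{a^2+\varepsilon}\big)t\Big).$$

*Proof.* Let $c_u(z)=\cos(u\sqrt z)$, an entire function of $z$, and put $C_u=c_u(\Delta-\lambda)$.

*Step 1: bounds for one wave.* The operator $C_u$ is a contraction on mean-zero functions in $L^2(X)$. By (2),
$$\|C_u(f-1)\|_2\ll e^{\rho R}.$$
It is also a contraction on $L^2(\mathbb H^n)$, where $\Delta\ge\rho^2\ge\lambda$. It solves the equation $(\partial_u^2+\Delta-\lambda)\psi=0$. Hence it enlarges supports by at most $u$, and it commutes with projection to $X$ on compactly supported data.

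Let $k_j$ be the restriction of $k$ to $\{j\le d(o,\cdot)<j+1\}$. By Cauchy–Schwarz on $\mathbb H^n$,
$$\|C_uf\|_1\le\sum_{j\ge0}\|C_uk_j\|_{L^1(\mathbb H^n)}\le\sum_{j\ge0}\operatorname{vol}B(o,u+j+1)^{1/2}\,\|k_j\|_{L^2(\mathbb H^n)}\ll e^{\rho u}.$$
Since $C_u1=\cosh(u\sqrt\lambda)\le e^{\rho u}$, also $\|C_u(f-1)\|_1\ll e^{\rho u}$. Hölder's inequality now gives
$$\|C_u(f-1)\|_p\le\|C_u(f-1)\|_1^{a/\rho}\,\|C_u(f-1)\|_2^{1-a/\rho}\ll e^{(\rho-a)R}\cosh(au).\tag{6}$$

*Step 2: a positive expansion.* We have
$$-c_u'(z)=\frac u2\int_0^uc_w(z)\,dw.$$
By induction, $(-1)^jc_u^{(j)}=\int c_w\,d\mu_{u,j}(w)$ for positive measures $\mu_{u,j}$ on $[0,u]$. Taylor's formula gives
$$c_u(z-\varepsilon)=\int c_w(z)\,d\mu_u(w),\qquad \mu_u=\sum_{j\ge0}\frac{\varepsilon^j}{j!}\mu_{u,j}.$$
Setting $z=0$ shows that $\mu_u$ has finite mass $\cosh(u\sqrt\varepsilon)$. Inserting this in (3) produces a finite positive measure $\nu_t$ on $[0,t]$ with
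$$\varphi_{\sqrt{z-\varepsilon}}(t)=\int c_u(z)\,d\nu_t(u)\qquad(z\in\mathbb C).$$

Taking $z=\Delta-\lambda$ gives $A_t=\int C_u\,d\nu_t(u)$. Taking $z=-a^2$ and using (6) then gives
$$\|A_tf-1\|_p\ll e^{(\rho-a)R}\int\cosh(au)\,d\nu_t(u)=e^{(\rho-a)R}\,\varphi_{i\sqrt{a^2+\varepsilon}}(t).$$
Now apply (5). ∎

**(M1) and (M2) for class (S).** Take $a=\rho/2$, so that $p=4/3$ and $\sqrt{a^2+\varepsilon}\le\rho/2+\varepsilon/\rho$. Then
$$\|A_tf-1\|_{4/3}\ll e^{\rho(R-t)/2+\varepsilon t/\rho}.$$
Both estimates follow, because $\varepsilon R\le\Lambda$ and, for large $R$, $\varepsilon\le\rho^2/4$.

**Proof of Theorem 2.** Let $k$ be uniform on $B(o,1)$, so that $d_{\rm geo}(t)=\frac12\|A_tf-1\|_1$. Put $t=R+s$. The exponent in Proposition 6 is $-\rho s+h(a)$, where
$$h(a)=t\sqrt{a^2+\varepsilon}-aR,\qquad h'(a)\le s.$$
At $a_0=R\sqrt{\varepsilon/(t^2-R^2)}$ we have
$$h(a_0)=\sqrt{\varepsilon(t^2-R^2)}\ge2a_0s.$$
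If $a_0\ge\rho/2$, the claimed bound is therefore trivial. Otherwise take $a=a_0+\rho/(2+2s)$. Then $a\le\rho$, $a^{-1}\ll1+s$ and $h(a)\le h(a_0)+\rho/2$, which proves the bound.

For optimality, take a closed genus-two surface with $\lambda_1=1/4$. One exists by continuity, since the Bolza surface has $\lambda_1>1/4$ and pinching a separating geodesic sends $\lambda_1$ to zero. Choose a corresponding eigenfunction $\phi$ and a point $x$ with $\phi(x)\ne0$. Then
$$\langle A_tf-1,\phi\rangle=\varphi_0(t)\,\phi(x)\int k\varphi_0 .$$
By (4), this surface has $d_{\rm geo}(t)\gg_{X,x} te^{-t/2}$ for $t\ge1$. ∎

## 4. Proof of Theorem 3

Notation introduced in this section is local to it. Let $\kappa=[F:\mathbb Q]$. Write $N$ for the absolute norm and $\tau$ for the divisor function on ideals. Fix $0<\delta<1/10$. It suffices to prove the theorem with $2\delta$ in place of $\delta$, and for large $T$.

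### 4.1. Reduction to a multiplicative function

Choose a pure quaternion $\mathbf i$ whose reduced norm is positive at the split real place. It is automatically positive at the other real places. After scaling, $\mathbf i^2=-a$ with $a\in\mathfrak o$ totally positive, so $K=F(\mathbf i)$ is a CM field.

Write the algebra as $K\oplus K\mathbf j$, with $\mathbf{ji}=-\mathbf{ij}$ and $\mathbf j^2=b\in\mathfrak o\setminus\{0\}$. Fix a positive even integer $D$ with
$$D\mathcal O\subset\mathfrak o+\mathfrak o\mathbf i+\mathfrak o_K\mathbf j.$$
Let $S$ be the set of primes dividing $abD$.

For $\gamma\in\mathcal O^1(\mathfrak q)$, write
$$D(\gamma-1)=u+w\mathbf i+\beta\mathbf j,\qquad u,w\in\mathfrak q,\quad\beta\in\mathfrak q\mathfrak o_K.$$
As in [SX], $\operatorname{trd}(\gamma-1)=-\operatorname{nrd}(\gamma-1)\in\mathfrak q^2$. Since $D$ is even, $u\in\mathfrak q^2$. The equation $\operatorname{nrd}\gamma=1$ becomes
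$$b\,N_{K/F}\beta=P(u,w),\qquad P(u,w)=u^2+2Du+aw^2\in\mathfrak q^2.$$

If $\|\gamma\|\le T$, then $u$ and $w$ lie in a box $\Omega\subset F\otimes\mathbb R$ with side $\asymp T$ at the split place and sides $\asymp1$ at the others. Here we use that the norm-one group is compact at the other places.

If $P(u,w)=0$, then $\beta=0$. Otherwise put $\mathfrak a=P(u,w)\mathfrak q^{-2}$, an integral ideal of norm $O(T^2)$. The integral ideal $\beta\mathfrak q^{-1}\mathfrak o_K$ has relative norm $\mathfrak a/(b)$. This ideal and $N_{K/F}\beta$ determine $\beta$ up to a unit of relative norm one, and in a CM field such units are roots of unity. So there are $O(r(\mathfrak a))$ choices of $\beta$, where $r$ is the multiplicative function
$$r(\mathfrak a)=\begin{cases}0&\text{if an inert prime outside $S$ divides $\mathfrak a$ exactly once},\\ \tau(\mathfrak a)&\text{otherwise.}\end{cases}$$

Every coset of a nonzero ideal $\mathfrak c$ has
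$$\frac Y{N\mathfrak c}+O\big(1+(T/N\mathfrak c)^{1-1/\kappa}\big)\tag{7}$$
points in $\Omega$, where $Y=\operatorname{vol}\Omega/\operatorname{covol}\mathfrak o\asymp T$. To see this, rescale the coordinates so that $\Omega$ is a cube and $\mathfrak c$ has covolume one. The product of the coordinates of every nonzero lattice vector is then $\gg1$ in absolute value. By Mahler's criterion the lattice has a fundamental domain of bounded diameter, which gives (7).

If $Q^2\ge T^{1-\delta}$, then (7) and the divisor bound give a total of
$$O\big(T^{\delta/2}(1+T/Q^2)(1+T/Q)\big)=O(T^{1/2+2\delta}).$$

From now on assume $Q^2<T^{1-\delta}$, and put $Z=Y^2/Q^3$. The pairs with $P(u,w)=0$ number $O(T/Q^2)=O(ZT^{-1/2})$. Let $\mathcal A$ be the multiset of ideals $\mathfrak a$ arising from all other pairs $(u,w)\in(\mathfrak q^2\cap\Omega)\times(\mathfrak q\cap\Omega)$. It remains to prove
$$\sum_{\mathfrak a\in\mathcal A}r(\mathfrak a)\ll Z.\tag{8}$$

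### 4.2. Local densities

Let $g(\mathfrak d)$ be the proportion of pairs in $\mathfrak q^2/\mathfrak q^2\mathfrak d\times\mathfrak q/\mathfrak q\mathfrak d$ satisfying $P(u,w)\in\mathfrak q^2\mathfrak d$. This function is multiplicative. Put $\theta=\delta/(2\kappa)$. Applying (7) to each pair of classes gives
$$\#\{\mathfrak a\in\mathcal A:\mathfrak d\mid\mathfrak a\}=Zg(\mathfrak d)+O(ZT^{-\theta})\qquad(N\mathfrak d\le T^\theta).\tag{9}$$

Let $q$ be a local generator of $\mathfrak q$ at $\mathfrak p$. Then $g(\mathfrak p^e)$ is the density of solutions $(U,W)$ of
$$q^2U^2+2DU+aW^2\equiv0\pmod{\mathfrak p^e}.$$
For $\mathfrak p\notin S$ this is a smooth affine conic modulo $\mathfrak p$. It has $N\mathfrak p$ points if $\mathfrak p\mid\mathfrak q$, and $N\mathfrak p\pm1$ points otherwise. Hensel's lemma then counts the solutions modulo $\mathfrak p^e$.

For $\mathfrak p\in S$ and fixed $U$, any two solutions satisfy $a(W-W')(W+W')\equiv0$. Hence there are $O(N\mathfrak p^{e/2})$ possible values of $W$. Thus, uniformly in $\mathfrak q$ and $e\ge1$,
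$$|N\mathfrak p^{e}g(\mathfrak p^e)-1|\le N\mathfrak p^{-1}\quad(\mathfrak p\notin S),\qquad g(\mathfrak p^e)\ll N\mathfrak p^{-e/2}\quad(\mathfrak p\in S).\tag{10}$$
In particular, $g(\mathfrak p)<1/2$ for $\mathfrak p\notin S$.

### 4.3. Sieving

We prove (8) by the method of Erdős [Er] and Shiu [Sh]. Put $z=T^{\theta/(\kappa+5)}$, and choose a constant $M\ge1$ such that $N\mathfrak a\le z^M$ on $\mathcal A$. The divisor bound gives $r(\mathfrak a)\ll z^{1/4}$. The *$y$-part* of an ideal is its largest divisor composed of primes of norm at most $y$.

We use the standard upper bound sieve [IK, Fundamental Lemma 6.3] in the following form. Suppose that subsets $E_p$ of a finite set, indexed by primes $p\le z$, satisfy
$$\#\bigcap_{p\mid d}E_p=Z_0\tilde g(d)+e_d$$
for squarefree $d\le z$. Suppose that $\tilde g$ is multiplicative and $0\le\tilde g(p)\le\min(A/p,1-1/A)$. Then the number of elements in no $E_p$ is
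$$\ll_AZ_0\prod_{p\le z}(1-\tilde g(p))+\sum_{d\le z}|e_d|.$$

**Claim.** Let $2\le y\le z$. Suppose the primes of $\mathfrak b$ have norm at most $y$, those of $\mathfrak e$ have norm greater than $y$, and $N(\mathfrak{be})\le z^2$. Then the number of $\mathfrak a\in\mathcal A$ that are divisible by $\mathfrak e$ and have $y$-part $\mathfrak b$ is
$$\ll\frac{Zg(\mathfrak b)g(\mathfrak e)\psi(\mathfrak b)}{\log y}+Zz^{-4},\qquad \psi(\mathfrak b)=\prod_{\mathfrak p\mid\mathfrak b,\ \mathfrak p\notin S}(1-g(\mathfrak p))^{-1}.\tag{11}$$

To prove this, consider the multiples of $\mathfrak{be}$ in $\mathcal A$. Sift them by the set $\mathcal P$ of primes outside $S$ that have norm at most $y$ and do not divide $\mathfrak b$. Let $E_p$ consist of the multiples divisible by some prime of $\mathcal P$ above $p$, and put
$$\tilde g(p)=1-\prod_{\mathfrak p\in\mathcal P,\ \mathfrak p\mid p}(1-g(\mathfrak p))\le\min(2\kappa/p,\,1-2^{-\kappa}).$$
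Inclusion–exclusion involves only moduli of norm at most $z^{\kappa+2}\le T^\theta$. So (9) gives the sieve hypothesis with $Z_0=Zg(\mathfrak{be})$ and $e_d\ll d^\kappa ZT^{-\theta}$. The sieve and Mertens' theorem in $F$ now give (11).

Put $y_j=z^{1/j}$ and $J=\lfloor\log z/(4M)\rfloor$. Say that $\mathfrak a$ has *type* $j$ if $j\ge1$ is least such that its $y_j$-part has norm at most $z$.

*Types $j>J$.* The $y_J$-part has norm greater than $z$, and $y_J\ll1$. So $\mathfrak a$ has a divisor $\mathfrak d$, composed of primes of bounded norm, with $z<N\mathfrak d\le z^2$. There are $(\log z)^{O(1)}$ such ideals, and each has $g(\mathfrak d)\ll z^{-1/2}$ by (10). By (9), these types contribute
$$\ll Zz^{-1/4}(\log z)^{O(1)}\ll Z.$$

*Types $j\le J$.* Let $\mathfrak b$ be the $y_j$-part of $\mathfrak a$. The ideal $\mathfrak a/\mathfrak b$ has at most $Mj$ prime factors, counted with multiplicity. Hence $r(\mathfrak a)\le2^{Mj}r(\mathfrak b)$.

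If $j=1$, put $\mathfrak e=(1)$. If $j\ge2$, the $y_{j-1}$-part has norm greater than $z$. Adjoining its remaining prime factors to $\mathfrak b$ one at a time produces $\mathfrak e\mid\mathfrak a$ with $z<N(\mathfrak{be})\le z^2$. The primes of $\mathfrak e$ have norms in $(y_j,y_j^2]$.

Put $\alpha=M/\log y_j\le1/4$. In both cases,
$$1\le e^{-M(j-1)}N(\mathfrak{be})^\alpha.$$
Sum (11) over the $O(z^2)$ possible pairs $(\mathfrak b,\mathfrak e)$, with the weight $\min(2^{Mj}r(\mathfrak b),z^{1/4})$. The contribution of type $j$ to (8) is
$$\ll Zz^{-1}+\frac{Z(2/e)^{Mj}}{\log y_j}\sum_{\mathfrak b}r(\mathfrak b)g(\mathfrak b)\psi(\mathfrak b)N\mathfrak b^\alpha\sum_{\mathfrak e}g(\mathfrak e)N\mathfrak e^\alpha .$$
In these sums we keep only the restrictions on prime factors, so both are Euler products.

For $N\mathfrak p\le y_j^2$ we have $N\mathfrak p^\alpha=1+O(\log N\mathfrak p/\log y_j)$. By (10) and Mertens' theorem, the sum over $\mathfrak e$ is therefore $O(1)$.

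In the sum over $\mathfrak b$, the factors at $S$ are bounded, and the others are
$$1+r(\mathfrak p)N\mathfrak p^{\alpha-1}+O(N\mathfrak p^{-3/2}).$$
Outside $S$, $r(\mathfrak p)$ is $2$ at split primes and $0$ at inert primes. Mertens' estimates in $K$ and $F$ give
$$\sum_{N\mathfrak p\le y}\frac{r(\mathfrak p)}{N\mathfrak p}=\log\log y+O(1),\qquad\sum_{N\mathfrak p\le y}\frac{\log N\mathfrak p}{N\mathfrak p}\ll\log y.$$
So the sum over $\mathfrak b$ is $O(\log y_j)$.

Type $j$ thus contributes $O(Zz^{-1}+Z(2/e)^{Mj})$. Summing over $j\le J$ proves (8), and with it Theorem 3. ∎

## 5. (M1) and (M2) for class (A)

Here $\rho=1/2$. Since $\Gamma(\mathfrak q)$ is normal in $\Gamma(\mathfrak o)$, we may take $o$ in a fixed compact set. Then $m\ll1$ and $\|\gamma\|\asymp e^{d(o,\gamma o)/2}$.

We also have $e^R\ll Q^3$. Indeed, $\mathcal O^1(\mathfrak o)/\mathcal O^1(\mathfrak q)$ embeds in the kernel of the reduced norm on $(\mathcal O/\mathfrak q\mathcal O)^\times$. Outside a fixed finite set of primes, the factor of this kernel at $\mathfrak p^e\|\mathfrak q$ is $SL_2(\mathfrak o/\mathfrak p^e)$, of order at most $N\mathfrak p^{3e}$. At the remaining primes its order is $O(N\mathfrak p^{3e})$, because the image of the norm contains all squares of units.

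Two discs of radius $r$ with centres $o,o'$ at distance $d$ intersect in area $O(e^{r-d/2})$. This follows from the identity
$$\cosh d(y,o)+\cosh d(y,o')=2\cosh(d/2)\cosh d(y,o''),$$
where $o''$ is the midpoint of the centres. Unfolding, and summing Theorem 3 over dyadic ranges with $\delta=1/4$, we get
$$\int_XF_r^2\,d\mathrm{vol}\ll e^r\sum_{d(o,\gamma o)\le2r}e^{-d(o,\gamma o)/2}\ll e^r\Big(1+\frac{e^r}{Q^3}\Big)\ll e^r(1+e^{r-R}).\tag{12}$$

By convexity, the part of a circle lying inside a disc is no longer than the perimeter of that disc. Thus
$$A_t\mathbf 1_{B(o,j+1)}\ll e^{j-t}\mathbf 1_{B(o,t+j+1)}.$$
Since $k\ll\sum_{j\ge0}e^{-4j}\mathbf 1_{B(o,j+1)}$, it follows that
$$A_tf\ll Ve^{-t}\sum_{j\ge0}e^{-3j}F_{t+j+1}.$$
For $t\le R$, (12) gives $\|F_{t+j+1}\|_2\ll V^{-1/2}e^{t/2+j}$. Hence
$$\|A_tf\|_2\ll e^{(R-t)/2}\qquad(0\le t\le R).\tag{13}$$
Together with $\|A_tf\|_1=1$ and Hölder's inequality, this proves (M1).

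Since $\lambda_1\ge3/16$, the spectral parameters on mean-zero functions are either real or of the form $ib$ with $0<b\le1/4$. For $t\ge1$, formula (4) gives, respectively,
$$e^{t/2}\varphi_\xi(t)=c(t)\Big(\frac{\sin\xi t}\xi+O(1)\Big),\qquad e^{t/2}\varphi_{ib}(t)\asymp\frac{\sinh bt}b.$$
The function $\sin(\xi t)/\xi$ is $1$-Lipschitz in $t$. Also $\sinh(b(R+s))\le(1+s)e^{bs}\sinh(bR)$ for $R\ge1$. In both cases, therefore,
$$|\varphi_\xi(R+s)|\ll(1+s)e^{-s/4}\big(|\varphi_\xi(R)|+e^{-R/2}\big).$$
The spectral theorem, (2) and (13) yield
$$\|A_{R+s}f-1\|_2\ll(1+s)e^{-s/4}\big(\|A_Rf\|_2+e^{-R/2}\|f\|_2\big)\ll(1+s)e^{-s/4}.$$
This implies (M2).

## 6. Proofs of Theorem 1 and Corollary 4

### Parts (a) and (b)

Let $k$ be uniform on $B(o,1)$. Then $A_tf$ is supported in $B(x,t+1)$. The first estimates in (a) and (b) follow from (1). The second estimate in (b) is (M2).

By Hölder's inequality,
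$$1\le\|A_Rf\|_{4/3}\,\pi(B(x,R+1))^{1/4}.$$
So (M1) shows that $E=B(x,R+1)$ has $\pi(E)\gg1$.

We finish with the argument of [FT]. Let $E'=\{y:d(x,y)\ge R+s\}$, where we may assume $s\ge2$, and put $u=s-2$. Finite propagation speed gives $\langle C_u\mathbf 1_E,\mathbf 1_{E'}\rangle=0$. Separating the constant and mean-zero parts, we obtain
$$\pi(E)\pi(E')\cosh(u\sqrt\lambda)\le\sqrt{\pi(E)\pi(E')}.$$
Hence $\pi(E')\ll e^{-2\sqrt\lambda s}$. ∎

### Part (c)

Let $D_t$ be the distance of the walk from $o$ in $\mathbb H^n$.

**Lemma 7.** Uniformly for $r\in\mathbb R$ and times $t\ge1$,
$$\mathbb P(D_t\le r)=\Phi\Big(\frac{r-vt}{\sigma\sqrt t}\Big)+O(t^{-1/2}),\qquad\mathbb P(r\le D_t\le r+1)\ll t^{-1/2}.$$

*Proof.* Use the upper half-space model with $o$ at height one. Let $b_t$ be minus the logarithm of the height of the walk. For Brownian motion, $b_t$ is normal with mean $vt$ and variance $\sigma^2t$. For the step-$\ell$ walk it is, as observed in [GK], a sum of $t$ independent copies of $\log(\cosh\ell-\omega_1\sinh\ell)$. By the Berry–Esseen theorem, both assertions hold for $b_t$.

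By rotational symmetry, the direction $\omega$ of the walk seen from $o$ is uniform and independent of $D_t$. Since $e^{b_t}=\cosh D_t-\omega_1\sinh D_t$,
$$D_t-W\le b_t\le D_t,\qquad W=\log\frac2{1-\omega_1}.$$
The variable $W$ is independent of $D_t$, with $\mathbb EW<\infty$ and $\mathbb P(W\le1)>0$. The second assertion follows from
$$\mathbb P(r\le D_t\le r+1)\,\mathbb P(W\le1)\le\mathbb P(r-1\le b_t\le r+1).$$
The first then follows from
$$0\le\mathbb P(b_t\le r)-\mathbb P(D_t\le r)\le\mathbb P(r<D_t\le r+W)\ll t^{-1/2}\,\mathbb E(1+W).\qquad∎$$

The law of the walk on $\mathbb H^n$ has an admissible density $k$ at a fixed time $t_0$. For Brownian motion take $t_0=1$, by the Gaussian bound on the heat kernel. For the step-$\ell$ walk take $t_0=6$. Indeed, (3) gives $|\varphi_\xi(\ell)|\ll(1+|\xi|)^{-\rho}$ for real $\xi$, and the Plancherel density is $O((1+|\xi|)^{2\rho})$. So the three-step law has an $L^2$ density. The six-step law therefore has a bounded, compactly supported density.

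Fix $L$, suppose $|vt-R|\le L\sqrt R$, and let constants depend on $L$. Let $\mathsf d(t)$ be the total variation distance from $\pi$ at time $t$, and put
$$R^*=R-\frac{\log R}{4\rho}.$$

*Lower bound.* Testing on $B(x,R^*)$ and using (1) gives
$$\mathsf d(t)\ge\mathbb P(D_t\le R^*)-O(R^{-1/2}).\tag{14}$$

*Upper bound.* Write $D=D_{t-t_0}$ and $\alpha=\mathbb P(D\le R)$. By Lemma 7, $\alpha\gg1$ for large $R$. The density of the walk on $X$ at time $t$ is
$$p=\mathbb E[A_Df]=p_1+p_2+p_3,$$
where the terms correspond to the events $D\le R^*$, $R^*<D\le R$ and $D>R$.

Split the range of $D$ into unit intervals. Lemma 7, (M1) and (M2) give
$$\|p_2\|_{4/3}\ll R^{-1/2}e^{\rho(R-R^*)/2}=R^{-3/8},\qquad\|p_3-(1-\alpha)\|_1\ll R^{-1/2}.$$
Pointwise,
$$(p-1)_+\le p_1+(p_2-\alpha)_++|p_3-(1-\alpha)|,\qquad(p_2-\alpha)_+\le\alpha^{-1/3}p_2^{4/3}.$$
Since $\mathsf d(t)=\int(p-1)_+\,d\pi$, we conclude that
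$$\mathsf d(t)\le\mathbb P(D_{t-t_0}\le R^*)+O(R^{-1/2}).\tag{15}$$

Combining (14), (15) and Lemma 7, and using $vt/R=1+O(R^{-1/2})$, gives
$$\mathsf d(t)=\Phi\Big(\frac{R^*-vt}{\sigma\sqrt{R/v}}\Big)+O_L(R^{-1/2}).$$
The main term equals $\eta$ at
$$t^*=\frac{R^*}v-\frac{\sigma\Phi^{-1}(\eta)}{v^{3/2}}\sqrt R.$$
Near $t^*$ it decreases at rate $\asymp_\eta R^{-1/2}$. Choose $L$ large in terms of $\eta$. Since $\mathsf d$ is non-increasing, $t_{\rm mix}(\eta)=t^*+O_\eta(1)$. ∎

### Corollary 4

We may assume that $q$ and $L$ are large. Take $o=2i$, and a small disc $U$ about $o$ whose $PSL_2(\mathbb Z)$-translates are disjoint. Each pair $\pm g$ in $SL_2(\mathbb Z/q)$ determines a copy of $U$ in $\Gamma(q)\backslash\mathbb H^2$. These copies are disjoint, and each has $\pi$-measure $\asymp|SL_2(\mathbb Z/q)|^{-1}$.

If $g$ has no lift of norm at most $Lq^{3/2}$, neither does $-g$. The distance from $x$ to the corresponding copy is then at least
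$$2\log(Lq^{3/2})-O(1)\ge R+2\log L-O(1).$$
Apply Theorem 1(a) with $\lambda\ge3/16$. ∎

## 7. Proof of Theorem 5

Let $H$ be the adjacency matrix divided by $2\sqrt q$. Let $T_u$ and $U_u$ be the Chebyshev polynomials, with $U_{-1}=0$. Non-backtracking paths of length $t\ge1$ are counted by the matrix
$$q^{t/2}\big(U_t(H)-q^{-1}U_{t-2}(H)\big);$$
see [NS]. Dividing by $(q+1)q^{t-1}$ gives the $t$-step operator $A_t$ of the non-backtracking walk. Since $U_t=\sum_{j=0}^tT_{|t-2j|}$,
$$A_t=q^{-t/2}\sum_{u=0}^tc_{t,u}T_u(H),\qquad0\le c_{t,u}\le2.$$

Let $f=N\mathbf 1_{\{x\}}$. The Ramanujan property gives
$$\|T_u(H)(f-1)\|_2\le q^{R/2}.$$
On the covering tree, $T_u(H)$ is an $\ell^2$-contraction, and a ball of radius $u$ has at most $3q^u$ vertices. On the graph, $T_u(H)1=\frac12(q^{u/2}+q^{-u/2})$. As in Proposition 6, it follows that
$$\|T_u(H)(f-1)\|_1\le3q^{u/2}.$$
Thus for $t=R+s\ge R$,
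$$\|A_tf-1\|_1\ll q^{-t/2}\sum_{u=0}^tq^{\min(u,R)/2}\ll(1+s)q^{-s/2}.$$
This is the first assertion.

Hölder's inequality gives $\|T_u(H)(f-1)\|_{4/3}\ll q^{(u+R)/4}$, and so $\|A_tf-1\|_{4/3}\ll q^{(R-t)/4}$. Hence (1), (M1) and (M2) hold at integer radii, with $2\rho=\log q$.

Lemma 7 also holds on the tree. Take $b_t$ to be the Busemann function of a fixed ray from the root. Its increments are independent and equal $+1$ or $-1$ with probabilities $q/(q+1)$ and $1/(q+1)$. Thus
$$v=\frac{q-1}{q+1},\qquad\sigma^2=\frac{4q}{(q+1)^2}.$$
Realize the position of the walk as the point at distance $D_t$ on an independent uniform ray. Let $W$ be twice the length of the overlap of the two rays. Then $D_t-W\le b_t\le D_t$, and $W$ has the properties used in Lemma 7.

The proof of Theorem 1(c) now applies with $t_0=0$ and $R^*=R-\frac12\log_qR$. This gives the stated formula. ∎
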